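\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.1in,right=1.1in,top=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\br}{\mathbf r}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Dense blow-up rates for the 4D heat equation]{TYPE II BLOW-UP RATES ARE DENSE FOR THE FOUR DIMENSIONAL ENERGY CRITICAL HEAT EQUATION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite time singularities of
\[
\partial_tu=\Delta u+u^3,\qquad x\in\R^4.
\]
The type II solutions predicted by Filippas, Herrero and Vel\'azquez grow like $(T-t)^{-L}$ up to logarithms, where $L$ is a positive integer. Type I solutions grow like $(T-t)^{-1/2}$. We prove that without radial symmetry the rates are not quantized, and that there is no gap between the exponents of the two types. For a dense set of $\beta\in(\frac12,\infty)$ there is a smooth solution with finite energy data such that
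\[
\|u(t)\|_{L^\infty}\sim C\,\frac{|\log(T-t)|^{\frac{4\beta+2}{3}}}{(T-t)^{\beta}}.
\]
In these solutions finitely many bubbles collide inside a singularity of ODE type.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $u$ be a solution of the energy critical heat equation $\partial_tu=\Delta u+|u|^{\frac4{n-2}}u$ in $\R^n$ which blows up at time $T$. The blow-up is of type I if $(T-t)^{\frac{n-2}4}\|u(t)\|_{L^\infty}$ stays bounded, and of type II otherwise. For $n\ge7$, type II blow-up was excluded by Wang and Wei \cite{WW} for positive solutions and by Miura, Takahashi and Zhou \cite{MTZ} in general. For $3\le n\le6$, Filippas, Herrero and Vel\'azquez \cite{FHV} formally obtained a discrete list of type II rates. Constructions for $n=3,5,6$ are given in \cite{dP3,dP5,H5,H6}.

This paper concerns dimension four:
\begin{equation}\label{eq}
\partial_tu=\Delta u+u^3,\qquad x\in\R^4 .
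\end{equation}
Here the predicted rates are
\begin{equation}\label{FHV}
\|u(t)\|_{L^\infty}\approx\frac{|\log(T-t)|^{\frac{2L}{2L-1}}}{(T-t)^L},\qquad L=1,2,\dots
\end{equation}
Schweyer \cite{S} constructed a radial solution with $L=1$. Del Pino, Musso, Wei and Zhou \cite{dP4} obtained this rate at several distinct points. Li, Sun and Wang \cite{LSW} treated $L=2$ and indicated how to reach larger $L$. In all these solutions one bubble concentrates at each singular point. By a theorem of T.~Kim \cite{K}, a radial solution bounded in $\dot H^1$ never has more than one bubble.

Two questions arise. Is \eqref{FHV} the complete list of power-like type II rates? Is Schweyer's rate the slowest, so that no exponent lies between $\frac12$ and $1$? We show that both answers are negative, and that the exponents which occur are dense in $(\frac12,\infty)$.

\subsection{Statement of the result}

\begin{thm}\label{main}
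There is a dense subset $\mathcal B$ of $(\frac12,\infty)$, containing $\frac7{10},\frac56,\frac74$ and $\frac{11}2$, with the following property. For every $\beta\in\mathcal B$ there is a smooth $u_0\in\dot H^1\cap L^\infty(\R^4)$ whose solution of \eqref{eq} blows up at a finite time $T$, only at the origin, and satisfies for some $C>0$
\begin{equation}\label{rate}
\|u(t)\|_{L^\infty}=(C+o(1))\frac{|\log(T-t)|^{\frac{4\beta+2}3}}{(T-t)^\beta}\qquad\text{as }t\to T.
\end{equation}
\end{thm}

The solutions are built from the stationary bubbles
\[
Q(x)=\frac1{1+|x|^2/8},\qquad Q_{\lambda,\xi}(x)=\frac1\lambda Q\Big(\frac{x-\xi}\lambda\Big)=\frac{8\lambda}{8\lambda^2+|x-\xi|^2},
\]
and from the solution $U$ of \eqref{eq} with $U(0)=2Q$, which has a type I singularity at the origin. From now on $T$ is the blow-up time of $U$.

Let $z=(z_1,\dots,z_N)$ be distinct points of $\R^4$, permuted by a finite group $G\subset O(4)$. Let $\cM(z)$ be the matrix with entries $|z_i-z_j|^{-2}$ off the diagonal and $0$ on it. A vector of \emph{charges} in $\R^N$ is \emph{invariant} if it is constant on each orbit. We call $z$ a \emph{cluster with constant $a$} if $\cM(z)$ is invertible on invariant vectors, the invariant solution $c$ of $\cM(z)c=\one:=(1,\dots,1)$ has no zero entry, and
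\begin{equation}\label{cluster}
2c_i\sum_{j\ne i}c_j\frac{z_i-z_j}{|z_i-z_j|^4}=a z_i,\qquad 1\le i\le N.
\end{equation}
Theorem \ref{main} follows from the next two results.

\begin{thm}\label{pde}
Let $z$ be a cluster with constant $a>\frac23$, and set
\begin{equation}\label{hR}
h(t)=U(0,t),\qquad R(t)=\exp\Big(-\frac{3a}2\int_0^th^2\Big).
\end{equation}
There are $t_0<T$ and a solution of \eqref{eq} on $[t_0,T)$, with $u(t_0)\in C^\infty\cap\dot H^1\cap L^\infty$, of the form
\[
u=U-\sum_{j=1}^N\operatorname{sgn}(c_j)\,Q_{\lambda_j,\xi_j}+\eps .
\]
As $t\to T$,
\[
\xi_j=R\,(z_j+o(1)),\qquad \lambda_j=\Big(\frac{|c_j|}8+o(1)\Big)hR^2,\qquad \sqrt{T-t}\,\|\eps(t)\|_{L^\infty}\to0 .
\]
\end{thm}

\begin{thm}\label{dense}
Every positive number is a limit of constants of clusters.
\end{thm}

\begin{rem}
(i) The exponent is $\beta=(3a-1)/2$. The four explicit values come from a square, a regular tetrahedron, an equilateral triangle and a pair of points. Thus four bubbles already give a type II blow-up slower than every rate in \eqref{FHV}.

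(ii) Our solutions are not radial and their energy tends to $-\infty$. The theorems say nothing about radial solutions or solutions bounded in $\dot H^1$. We also do not claim that every $\beta>\frac12$ occurs.

(iii) The closest earlier construction is Harada's \cite{H6}, in which one radial bubble sits in an ODE singularity of the opposite sign in dimension six. Reduced systems governed by an interaction matrix appear in \cite{CdPM} and, for $n\ge7$, in \cite{KM}. Bubbles were arranged along tori in the elliptic work \cite{dPMPP}. We also borrow three techniques: corrected modulation parameters as in \cite{RS,LSW}, topological selection of the data as in \cite{BK,MZ,LSW}, and the blow-up argument for weighted estimates that is customary in gluing constructions.
\end{rem}

\subsection{Notations}
We write $\tau=T-t$ and $s=-\log\tau$. The $L^2(\R^4)$ product is $(\cdot,\cdot)$, and $\varrho(y)=(4\pi)^{-2}e^{-|y|^2/4}$. The function $\chi\ge0$ is a smooth radial cutoff, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. We set
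\[
H=-\Delta-3Q^2,\qquad Z^0=Q+y\cdot\nabla Q,\qquad Z^k=\partial_kQ\quad(1\le k\le4).
\]
It is classical (see \cite{BE}) that the $Z^k$ span the kernel of $H$ in $\dot H^1$, and that the negative spectrum of $H$ is one simple eigenvalue $-\varsigma$. Its eigenfunction $\psi$ is radial, positive and exponentially decaying. Note that $Z^0\notin L^2$.

\subsection{Strategy of the proof}

\step{Step 1: The reduced dynamics.}
Away from its centre, a bubble is close to the potential $8\lambda|x-\xi|^{-2}$. Its scale reacts quickly to the value of the surrounding field, and its centre moves slowly along the gradient of that field. We therefore ask that the other bubbles cancel the background $h$ at each centre. For bubbles at mutual distances of order $R$, this gives $\lambda\approx hR^2$ and $R'/R=-\frac32ah^2$. Since $h^2\sim1/(2\tau)$, the geometric constant $a$ becomes an exponent.

\step{Step 2: Clusters with a prescribed constant.}
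We place one bubble at the origin and three cosets of a lattice on a long thin torus around it. Then $a$ is inversely proportional to the charge per unit length that a unit field induces on the torus. This induced charge changes sign as the lattice is sheared, which lets $a$ approach any positive number.

\step{Step 3: Control of the remainder.}
We bound $\eps$ in a weighted $L^\infty$ norm by compactness. The main obstacle is the slow decay of $Z^0$, which couples all the scales. It is removed by a logarithmic gain in the oscillation of the $\lambda_j$. Finitely many unstable modes remain, and they are controlled by the choice of the data.

Section \ref{s2} describes the profile and proves Theorem \ref{dense}. Section \ref{s3} sets up the bootstrap and derives the modulation equations. Section \ref{s4} closes the bootstrap and proves Theorems \ref{pde} and \ref{main}. Two auxiliary lemmas are proved in the appendices.

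\section{APPROXIMATE PROFILE}\label{s2}

\subsection{The background}
The following lemma is proved in Appendix \ref{appA}.

\begin{lem}\label{bg}
The solution $U$ is smooth and positive, belongs to $\dot H^1$, vanishes at spatial infinity, and blows up at a finite time $T$. For $t$ near $T$ and every $\alpha\in(0,1)$,
\begin{equation}\label{U1}
U^2\le\frac2{3\tau},\qquad|\nabla U|\lesssim\tau^{-1},\qquad|\partial_tU|\lesssim\tau^{-3/2},\qquad U\le C_\alpha|x|^{-1-\alpha}.
\end{equation}
The function $v(y,s)=\sqrt{2\tau}\,U(\sqrt\tau y,t)-1$ tends to $0$ locally uniformly, and
\begin{equation}\label{U2}
\|v(s)\|_{L^2(\varrho)}\lesssim\frac1s,\qquad 2\tau h^2=1+\frac4{3s}+O\Big(\frac{\log s}{s^2}\Big).
\end{equation}
\end{lem}

\subsection{The reduced energy}
A configuration $p=(p_1,\dots,p_N)$ is \emph{equivariant} if $gp_i=p_j$ whenever $g\in G$ and $gz_i=z_j$. These configurations form a vector space. Where $\cM(p)$ is invertible on invariant vectors, let $q(p)$ be the invariant solution of $\cM(p)q=\one$ and put $F(p)=\one\cdot q(p)$. Since $dF=-q\cdot(d\cM)q$, the gradient of $F$ in this space is
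\begin{equation}\label{gradF}
\nabla_iF=4q_i\sum_{j\ne i}q_j\frac{p_i-p_j}{|p_i-p_j|^4}.
\end{equation}
So \eqref{cluster} reads $\nabla F(z)=2az$. As $F$ is homogeneous of degree two, this says that $z$ is a critical point of $F(p)/|p|^2$ among equivariant configurations, with critical value $a$.

For a pair, an equilateral triangle, a regular tetrahedron and a square inscribed in the unit sphere and centred at $0$, symmetry gives \eqref{cluster} with $c_i=a=(\sum_{j\ne1}|z_1-z_j|^{-2})^{-1}$. The respective values are
\begin{equation}\label{examples}
a=4,\quad\tfrac32,\quad\tfrac89,\quad\tfrac45 .
\end{equation}

\subsection{Construction of the clusters}

\begin{proof}[Proof of Theorem \ref{dense}]
Fix $a>0$. For an invertible symmetric $3\times3$ matrix $M$, write $S(M)=\one\cdot M^{-1}\one$. In all lattice sums, a fraction with zero denominator is omitted.

\step{Step 1: Planar lattice sums.}
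Let $\omega=\omega_1+i\omega_2$ with $\frac32\le\omega_2\le2$, and let $o_1=0$, $o_2=\frac12$, $o_3=\frac\omega2$. The sums
\[
e_{ij}(\omega)=\frac{\omega_2}\pi\sum_{v\in\Z+\omega\Z}\Big(\frac1{|v+o_j-o_i|^2}-\frac1{|v|^2}\Big)
\]
converge absolutely. We add them row by row, using
\[
\sum_{m\in\Z}\frac1{(m+\alpha)^2+d^2}=\frac\pi d\Big(1+2\sum_{k\ge1}e^{-2\pi kd}\cos2\pi k\alpha\Big),
\]
together with $\sum_m(m+\frac12)^{-2}=\pi^2$, $\sum_{m\neq0}m^{-2}=\pi^2/3$ and $\sum_{n\ge0}(\frac1{n+1/2}-\frac1{n+1})=2\log2$. The result is
\[
e_{12}=\frac{2\pi\omega_2}3+r_{12},\qquad e_{j3}=4\log2-\frac{\pi\omega_2}3+r_{j3}\quad(j=1,2).
\]
The remainders are smooth and $2$-periodic in $\omega_1$. Since $e^{-3\pi/2}<0.009$, they satisfy
\[
|r_{ij}|\le\sum_{k,l\ge1}\frac8le^{-\pi kl\omega_2}<0.08,\qquad
|\partial_{\omega_2}r_{ij}|\le\sum_{k,l\ge1}8\pi ke^{-\pi kl\omega_2}<\frac14 .
\]
Hence $e_{12},e_{13},e_{23}$ are positive, and $D=\sqrt{e_{13}}+\sqrt{e_{23}}-\sqrt{e_{12}}$ has $\partial_{\omega_2}D<0$. At $\omega_2=\frac32$ we have $e_{12}<3.3$ and $e_{j3}>1.1$, so $D>0$. At $\omega_2=2$ we have $e_{12}>4.1$ and $e_{j3}<0.8$, so $D<0$. The zero set of $D$ is therefore a smooth periodic graph $\omega_2=f(\omega_1)$. Let $\omega^*$ be a lowest point of this graph.

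\step{Step 2: A nondegenerate zero of the induced charge.}
Let $\Gamma_*=e^{i\pi/4}(\Z+\omega^*\Z)\subset\R^2$. Whenever we apply a linear map to a lattice, we apply it to the $o_j$ too and keep their names. We use the parameters
\[
\br=(\theta,n_1,n_2)\in\R\times\R^2\times\R^2,\qquad\gamma\in\R,
\]
all near $0$, and put $n_3=0$. With $g(v_1,v_2)=(v_1,e^\theta(v_2+\gamma v_1))$, define
\[
E_{ij}(\br,\gamma)=\sum_{v\in\Gamma_*}\Big(\frac1{|n_i-n_j|^2+|g(v+o_j-o_i)|^2}-\frac1{|gv|^2}\Big).
\]
This symmetric matrix has zero diagonal and determinant $2E_{12}E_{13}E_{23}>0$. We claim that $S_*=S(E)$ satisfies
\begin{equation}\label{nondeg}
S_*=0,\quad\nabla_\br S_*=0,\quad\det\nabla_\br^2S_*\ne0,\quad\partial_\gamma S_*\ne0\qquad\text{at }(\br,\gamma)=0 .
\end{equation}

For $\{i,j,k\}=\{1,2,3\}$, the entries of $q=E^{-1}\one$ are
\[
q_i=\frac{E_{jk}(E_{ij}+E_{ik}-E_{jk})}{\det E}.
\]
Thus $S_*\det E$ is Heron's polynomial in $\sqrt{E_{12}},\sqrt{E_{13}},\sqrt{E_{23}}$. Near $0$ it is a positive multiple of $\sqrt{E_{13}}+\sqrt{E_{23}}-\sqrt{E_{12}}$. At $0$ we obtain $S_*=0$, $q_1>0$, $q_2>0$ and $q_3=-q_1-q_2$.

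Suppose first that $n_1=n_2=0$. The lattice $g\Gamma_*$ is similar to $\Z+\omega\Z$, where $\omega=g(e^{i\pi/4}\omega^*)/g(e^{i\pi/4})$ has imaginary part
\[
\omega_2=\frac{2e^\theta\omega_2^*}{1+e^{2\theta}(1+\gamma)^2}.
\]
So $S_*$ is a smooth positive multiple of $f(\omega_1)-\omega_2$. For $\gamma=0$ we have $\omega_2=\omega_2^*/\cosh\theta$. Since $f'(\omega_1^*)=0$ and $f''(\omega_1^*)\ge0$, it follows that $\partial_\theta S_*=0$, $\partial_\theta^2S_*>0$ and $\partial_\gamma S_*>0$ at $0$.

Next, $S_*$ is even in $(n_1,n_2)$. At $\theta=\gamma=0$ its quadratic part is
\[
2\sum_{i<j}q_iq_jk_{ij}|n_i-n_j|^2,\qquad k_{ij}=\sum_{v\in\Gamma_*}|v+o_j-o_i|^{-4}.
\]
In each of the two components of the $n_j$, the determinant of this form is a nonzero multiple of
\[
q_1k_{12}k_{13}+q_2k_{12}k_{23}+q_3k_{13}k_{23}=q_1k_{13}(k_{12}-k_{23})+q_2k_{23}(k_{12}-k_{13}).
\]
The two nearest points give $k_{12}\ge32$. A row at distance $d$ contributes at most $d^{-4}+\frac\pi2d^{-3}$ to $k_{j3}$. The rows lie in pairs at distances at least $\frac34,\frac94,\frac{15}4,\dots$, so $k_{13},k_{23}<15$. The form is thus nondegenerate, and \eqref{nondeg} follows.

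\step{Step 3: Rolling the plane into a cylinder.}
The directions of the vectors of a lattice are dense. Hence there are rotated copies $\Gamma_B\to\Gamma_*$, with $B\to\infty$ along a sequence, such that $(0,2\pi B)\in\Gamma_B$. Write $n_j=(n_j',n_j'')$ and $B_j=Be^\theta+n_j''$, and put
\begin{gather*}
D_{ij}(v)=|n_i-n_j|^2+v_1^2+4B_iB_j\sin^2\frac{v_2+\gamma v_1}{2B},\\
M^B_{ij}=\sum_{\substack{v\in\Gamma_B\\-\pi B<v_2\le\pi B}}\frac1{D_{ij}(v+o_j-o_i)},\qquad E^B_{ij}=M^B_{ij}-M^B_{33}.
\end{gather*}
For large $|v|$ within bounded distance of the strip of summation, $D_{ij}(v)\approx|v|^2$. If $\partial$ is a derivative of order at most two in $(\br,\gamma)$, then
\[
|\partial D_{ij}|\lesssim|v|^2,\qquad|\nabla_v\partial D_{ij}|+|\partial(D_{ij}-D_{33})|\lesssim|v|+|v|^2/B .
\]
Consequently $M^B_{33}=O(\log B)$ in $C^2$. Moreover, the term of index $v$ in $E^B_{ij}$ is $O(|v|^{-3}+B^{-1}|v|^{-2})$ in $C^2$, so the terms with $|v|>\rho$ contribute $O(\rho^{-1}+B^{-1}\log B)$. Each single term converges. Hence $E^B\to E$ in $C^2$ near $0$.

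Let $\nu=4\pi^2B/\omega_2^*$ and $S_0=-1/(3a\nu^2)$, and define
\[
\Psi_B=(1-S_0M^B_{33})\,S(E^B)-S_0 .
\]
Since $S_0=O(B^{-2})$, we have $\Psi_B\to S_*$ in $C^2$. By \eqref{nondeg}, the map $(S_*,\nabla_\br S_*)$ has a nondegenerate zero at $0$. So for large $B$ there is $(\br,\gamma)$, tending to $0$ with $1/B$, at which $\Psi_B=0$, $\nabla_\br\Psi_B=0$ and $\nabla^2_\br\Psi_B$ is invertible. At this point
\[
1+M^B_{33}S(E^B)=(1-S_0M^B_{33})^{-1}\ne0 .
\]
Therefore $M^B=E^B+M^B_{33}\one\one^{T}$ is invertible nearby, and
\[
(M^B)^{-1}\one=\frac{(E^B)^{-1}\one}{1+M^B_{33}S(E^B)},\qquad S(M^B)-S_0=\frac{\Psi_B}{1+M^B_{33}S(E^B)} .
\]
Thus $\br\mapsto S(M^B)$ has a nondegenerate critical point with value $S_0$, at which $(M^B)^{-1}\one$ has no zero entry.

Fix such a $B$. The critical point persists under small changes of $\gamma$, with a value as close to $S_0$ as we wish. We use this freedom to arrange that the sheared lattice
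\[
\Gamma=\{(v_1,v_2+\gamma v_1):v\in\Gamma_B\}
\]
contains a nonzero horizontal vector. It still contains $(0,2\pi B)$, and its covolume is $\omega_2^*$.

\step{Step 4: Closing the cylinder around a central point.}
Let $A\to\infty$ with $(2\pi A,0)\in\Gamma$, and put $A_j=A+n_j'$. In $\R^4=\mathbb C^2$, consider the origin together with the three sets
\[
\{(A_je^{iv_1/A},B_je^{iv_2/B}):v\in o_j+\Gamma\},\qquad j=1,2,3 .
\]
Each set has $\nu A$ points. Let $G$ be generated by complex conjugation and by the rotations $(e^{iv_1/A},e^{iv_2/B})$, $v\in\Gamma$. It fixes no nonzero vector. Since $2o_j\in\Gamma$, the three sets are orbits, and the stabilizer of each of their points fixes only the plane obtained by varying $A_j$ and $B_j$. The equivariant configurations are therefore parametrized by the six radii. Up to dilation, they are locally parametrized by $\br$.

Let $M_{ij}$ be the sum of the inverse squared distances from one point of the $i$-th orbit to the other points of the $j$-th orbit. These squared distances are
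\[
|n_i-n_j|^2+4A_iA_j\sin^2\frac{v_1}{2A}+4B_iB_j\sin^2\frac{v_2}{2B},\qquad v\in o_j-o_i+\Gamma .
\]
For $|v_1|\le\pi A$, their inverses are $O((1+v_1^2)^{-1})$, together with their derivatives in $\br$. By dominated convergence, $M\to M^B$ in $C^2$.

Put $e_j=A^2/(A_j^2+B_j^2)$, so that $e\to\one$ in $C^2$. Let $c_0$ be the central charge and $c\in\R^3$ the charges on the three orbits. The equation defining the charges becomes
\[
Mc+A^{-2}c_0\,e=\one,\qquad e\cdot c=A/\nu .
\]
Near the critical point of Step 3 and for large $A$, this system is invertible. Its solution satisfies, in $C^2$,
\[
\frac{c_0}{A^3}=\frac{A^{-1}e\cdot M^{-1}\one-\nu^{-1}}{e\cdot M^{-1}e}\longrightarrow-\frac1{\nu S(M^B)},\qquad
\frac cA\longrightarrow\frac{(M^B)^{-1}\one}{\nu S(M^B)} .
\]
In particular no charge vanishes, and
\[
\frac{F(p)}{|p|^2}=\frac{c_0+\nu A\,\one\cdot c}{\nu A\sum_j(A_j^2+B_j^2)}\longrightarrow-\frac1{3\nu^2S(M^B)}\qquad\text{in }C^2 .
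\]
The limit has a nondegenerate critical point with value arbitrarily close to $-1/(3\nu^2S_0)=a$. For large $A$ the same holds for $F/|p|^2$, and this critical point is the required cluster.
\end{proof}

\section{THE TRAPPED REGIME}\label{s3}

Fix a cluster with $a>\frac23$, and let $\iota_j=-\operatorname{sgn}c_j$. All solutions below are $G$-invariant and start at a time $t_0$ close to $T$. Implicit constants depend only on the cluster. The symbol $o(1)$ denotes a quantity that tends to $0$ as $t_0\to T$, uniformly over the solutions and times considered.

\subsection{Modulation theory}
With $h,R$ as in \eqref{hR}, set
\[
\eta=hR,\qquad\ell=hR^2=\eta R,\qquad\sigma=\frac{3a}4-\frac12>0 .
\]
By Lemma \ref{bg}, $h\approx\tau^{-1/2}$ and $\eta=\tau^{\sigma+o(1)}$, so $\ell\ll R\ll\sqrt\tau$. These quantities have logarithmic derivatives $O(1/\tau)$. Put
\begin{gather*}
\delta=\frac{\min(\sigma,1)}{20},\qquad\kappa=\frac\delta{20\sigma+10},\\
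w_0=\tau^{\delta-\frac12},\qquad w(\rho)=w_0\Big(\frac{\sqrt\tau}\rho\Big)^\kappa,\qquad\mu=\frac{\sqrt s\,w(R)}h .
\end{gather*}
These choices give
\begin{equation}\label{sizes}
\tau^{-\delta}h\eta\ll w_0\le w(\rho)\lesssim\tau^{0.9\delta}h\qquad\text{for }\ell\le\rho\le\sqrt\tau .
\end{equation}

We decompose the solution as
\begin{equation}\label{dec}
u=U+\sum_j\iota_jQ_j+\eps,\qquad\int\eps(\xi_j+\lambda_jy)\,\chi(y)Z^k(y)\,dy=0\quad\text{for all }j,k,
\end{equation}
where $Q_j=Q_{\lambda_j,\xi_j}$. The matrix $(Z^k,\chi Z^l)$ is diagonal and invertible. By the implicit function theorem, the decomposition persists as long as $\lambda_j\approx\ell$, $|\xi_i-\xi_j|\approx R$ and $|\eps|\lesssim h$. The parameters are locally unique, hence compatible with $G$. They are $C^1$ in time and continuous with respect to the data. We normalize them by
\[
p_j=\frac{\xi_j}R,\qquad q_j=-\frac{8\iota_j\lambda_j}\ell,\qquad m=\cM(p)q-\one .
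\]
The weight for $\eps$ is
\[
W=w(d)+W_{\rm out},\qquad d=\ell+\min_j|x-\xi_j|,\qquad W_{\rm out}=w_0\min\Big(\frac{|x|^4}{\tau^2},\tau^{-\delta/2}\Big).
\]
Note that $W\lesssim\tau^{\delta/2}h$ everywhere, and that $W\approx w(d)$ for $|x|\le\sqrt\tau$.

Fix $c_*\in(0,1)$ with $10c_*\le\min_{i\ne j}|z_i-z_j|$. For a given bubble $i$, write $r=|x-\xi_i|$, $\chi_\rho=\chi((x-\xi_i)/\rho)$, and
\[
\phi_i=u-\iota_iQ_i,\qquad Y_i=\frac{8(r^2-8\lambda_i^2)}{(r^2+8\lambda_i^2)^2},\qquad X_i=\frac{16(x-\xi_i)}{(r^2+8\lambda_i^2)^2}.
\]
Then $\partial_tQ_i=\lambda_i'Y_i+\lambda_i\xi_i'\cdot X_i$, and $\Delta+3Q_i^2$ annihilates $Y_i$ and $X_i$. The corrected positions are
\begin{equation}\label{ptilde}
\tilde p_i=\frac1R\Big(\xi_i+\frac{3\iota_i\lambda_i}{8\pi^2}J_i\Big),\qquad J_i=(\phi_i,\chi_{c_*R}X_i).
\end{equation}
Let $\mathcal A=\frac34(a-\frac12\nabla^2F(z))$, a symmetric operator on equivariant configurations. Choose $\delta'\in(\frac\delta4,\frac\delta2)$ such that $\mathcal A+\delta'$ is invertible. We follow finitely many scalar \emph{modes} $V_k(t)$, of four kinds.
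\begin{enumerate}
\item[(a)] Core modes: $\sqrt s\,w(\ell)^{-1}\int\eps(\xi_i+\lambda_iy)\psi(y)\,dy$, one for each orbit.
\item[(b)] Charge modes: the coordinates of $m/\mu$ in an orthonormal eigenbasis of $\cM(z)$ on invariant vectors.
\item[(c)] Position modes: the coordinates of $\tau^{-\delta'}(\tilde p-z)$ in an orthonormal eigenbasis of $\mathcal A$.
\item[(d)] Outer modes: $\sqrt s\,w_0^{-1}\int(u-U)(\sqrt\tau y)\,\mathfrak h_l(y)\varrho(y)\,dy$. Here the $\mathfrak h_l$ are eigenfunctions of $\Delta-\frac y2\cdot\nabla$ forming a basis of the $G$-invariant polynomials of degree at most two.
\end{enumerate}

We consider data with
\begin{equation}\label{init}
|\eps(t_0)|\lesssim s(t_0)^{-1/2}\,W(t_0).
\end{equation}
Let $[t_0,T_{exit})\subset[t_0,T)$ be the maximal interval on which $u$ exists, \eqref{dec} holds, and
\begin{equation}\label{boot}
\|\eps/W\|_{L^\infty}<1,\qquad|p-z|+|q-c|<\tau^{\delta/8},\qquad\max_k|V_k|<2 .
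\end{equation}
In the rest of this section all times belong to this interval. In particular $\lambda_j\approx\ell$ and $|m|\lesssim\mu$.

\subsection{Modulation equations}
The field acting on the $i$-th bubble is modelled on
\[
P_i(x)=h-\sum_{j\ne i}\frac{\ell q_j}{|x-\xi_j|^2}.
\]
This function is harmonic for $r\le3c_*R$, and $P_i(\xi_i)=-hm_i$. On that ball \eqref{U1} gives $\phi_i-\eps=P_i+O(h\eta)$. Hence
\begin{equation}\label{field}
\phi_i=P_i+O(w(d)),\qquad|\phi_i|\lesssim h\qquad\text{for }r\le3c_*R .
\end{equation}

\begin{lem}[Rough bounds]\label{rough}
There is $\delta_1>0$ such that, if $|x|\le\sqrt\tau$ and $\xi_i$ is the centre nearest to $x$, then
\begin{equation}\label{epseq}
\partial_t\eps=\Delta\eps+3Q_i^2\eps-\sum_j\iota_j\partial_tQ_j+\mathcal E,\qquad|\mathcal E|\lesssim\Big(\frac{\tau^{\delta_1}}{d^2}+\frac1\tau\Big)w(d).
\end{equation}
Moreover,
\begin{equation}\label{speed}
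|\lambda_j'|+|\xi_j'|\lesssim w(\ell),\qquad|p'|\lesssim w(\ell)/R .
\end{equation}
\end{lem}

\begin{proof}
Expanding $u^3$ gives the equation with
\[
\mathcal E=3Q_i^2(\phi_i-\eps)+3\iota_iQ_i\phi_i^2+\phi_i^3-U^3-\sum_{j\ne i}\iota_jQ_j^3 .
\]
We have $Q_i\lesssim\ell/d^2$, and $Q_j\lesssim\min(h,\ell/d^2)$ for $j\ne i$. Also $|\phi_i|\lesssim h$ and $|\phi_i-\eps|\lesssim h(\mu+d/R)$. Therefore
\[
d^2|\mathcal E|\lesssim h\mu(\ell/d)^2+h\eta+d^2h^2w(d).
\]
The first term is at most $\sqrt s\,\eta^\kappa w(d)$, and the second is controlled by \eqref{sizes}. This proves \eqref{epseq}.

Let $\Sigma=\max_j(|\lambda_j'|+|\xi_j'|)$. Differentiate the orthogonality conditions in \eqref{dec}, insert \eqref{epseq}, and move $\Delta$ onto the test function. This yields
\[
\Sigma\lesssim w(\ell)+\big(\eta^2+\ell w(\ell)\big)\Sigma .
\]
The last two terms come from the other bubbles and from the motion of the test function. They are absorbed on the left. Since $|R'|\lesssim h\eta$, the bound on $p'$ follows.
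\end{proof}

We write $[f]$ for the increment of $f$ over a time interval $I$. On the intervals below, $\tau,h,R,\ell$ vary by bounded factors, and the estimates may be evaluated at the right endpoint.

\begin{prop}[Improved modulation]\label{improved}
\textup{(i)} If $\ell\le\rho\le\sqrt\tau$ and $|I|\le\rho^2$, then
\begin{equation}\label{osc}
|[\lambda_i]|\lesssim\frac{\rho^2w(\rho)}{(1+\log(\rho/\ell))^{1/4}} .
\end{equation}
\textup{(ii)} If $|I|\lesssim R^2$, then $|[m]|\lesssim\mu/s$. If $I=[t_1,t_1+c_*^2R(t_1)^2]$, then
\begin{equation}\label{mlaw}
[m]=\frac{2c_*^2}{\sigma s}\big(\cM(z)m(t_1)+o(\mu)\big).
\end{equation}
\textup{(iii)} We have $|\tilde p-p|\lesssim\eta^2$ and
\begin{equation}\label{plaw}
\tilde p'=\frac32h^2\Big(a\tilde p-\frac12\nabla F(\tilde p)+O(\tau^{0.8\delta})\Big).
\end{equation}
\end{prop}

\begin{proof}
We drop the index $i$ where possible. The starting point is the exact equation
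\begin{equation}\label{phieq}
\iota\,(\lambda'Y+\lambda\xi'\cdot X)+\partial_t\phi=(\Delta+3Q_i^2)\phi+3\iota Q_i\phi^2+\phi^3 .
\end{equation}

\step{Step 1: An identity for the scale.}
Let $\ell\le\rho\le c_*R(t_1)$ be independent of time, where $t_1$ is the left endpoint of $I$ and $|I|\le\rho^2$. Test \eqref{phieq} against $\chi_\rho Y$. The term with $\xi'$ vanishes by parity. By \eqref{field} and \eqref{speed}, the nonlinear terms and $(\phi,\partial_t(\chi_\rho Y))$ are bounded by a multiple of
\[
\int_{r\le2\rho}\Big(\frac{\ell h^2}{d^4}+\frac{h^3}{d^2}+\frac{hw(\ell)}{d^3}\Big)\lesssim h\eta .
\]
Hence
\begin{equation}\label{scaleid}
\iota\,(Y,\chi_\rho Y)\lambda'+\frac d{dt}(\phi,\chi_\rho Y)=(\phi,K)+O(h\eta),\qquad K=2\nabla\chi_\rho\cdot\nabla Y+Y\Delta\chi_\rho .
\end{equation}
The function $K$ is radial about $\xi$, of size $O(\rho^{-4})$, and supported in $\rho\le r\le2\rho$. Direct computation gives
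\[
\int K=32\pi^2+O(\ell^2/\rho^2),\qquad(Y,\chi_\rho Y)=128\pi^2\log(\rho/\ell)+O(1)\approx1+\log(\rho/\ell).
\]
By \eqref{field} and the mean value property of $P_i$,
\begin{equation}\label{meanv}
\begin{aligned}
(\phi,\chi_\rho Y)&=-hm_i\int\chi_\rho Y+O(\rho^2w(\rho)),\\
(\phi,K)&=-hm_i\int K+O(w(\rho)).
\end{aligned}
\end{equation}
The factor $(Y,\chi_\rho Y)$ depends on time only through $\lambda$. So $\int_I(Y,\chi_\rho Y)\lambda'\,dt$ equals $[\lambda]$ times the value of this factor at an intermediate scale. Integrating \eqref{scaleid}, we obtain
\begin{equation}\label{osc0}
|[\lambda]|\lesssim\frac{\rho^2(h\mu+w(\rho))}{1+\log(\rho/\ell)} .
\end{equation}

\step{Step 2: Proof of \textup{(i)}.}
Recall that $h\mu=\sqrt s\,w(R)$. If $\rho\le\sqrt{\ell R}$, then $h\mu\lesssim w(\rho)$. If $\sqrt{\ell R}\le\rho\le\sqrt\tau$, then $\log(\rho/\ell)\approx s$. So \eqref{osc0} implies \eqref{osc} for $\rho\le c_*R$.

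For larger $\rho$ we have two bounds. Adding \eqref{osc0} over subintervals gives
\[
|[\lambda]|\lesssim\rho^2w(R)/\sqrt s .
\]
On the other hand, $q=\cM(p)^{-1}(\one+m)$ and \eqref{speed} give
\[
|[\lambda]|\lesssim\ell\big(\mu+|[p]|+\rho^2/\tau\big)\lesssim\sqrt s\,R^2w(R)+\rho^2h\eta .
\]
Use the first bound for $\rho\le R\sqrt s$ and the second for $\rho\ge R\sqrt s$. In both cases $|[\lambda]|\lesssim s^{(\kappa-1)/2}\rho^2w(\rho)$, which proves \eqref{osc}.

\step{Step 3: Proof of \textup{(ii)}.}
For $|I|\lesssim R^2$, the relative changes of $h,R,\ell$ are $O(\eta^2)$, and $|[p]|\lesssim\eta=o(\mu/s)$. By \eqref{osc0}, $|[q]|+|[m]|\lesssim\mu/s$.

Now take $\rho=c_*R(t_1)$ and $|I|=\rho^2$. Then $w(\rho)=o(h\mu)$, and $\rho^{-2}\int\chi_\rho Y$ equals a constant up to $o(1)$. So \eqref{meanv} gives $[(\phi,\chi_\rho Y)]=o(\rho^2h\mu)$, and \eqref{scaleid} integrates to
\[
\iota_i[\lambda_i]=-\frac{\rho^2h}{4\sigma s}\big(m_i(t_1)+o(\mu)\big).
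\]
Thus $[q]=2c_*^2(\sigma s)^{-1}(m(t_1)+o(\mu))$. Multiplying by $\cM(p)=\cM(z)+o(1)$ gives \eqref{mlaw}.

\step{Step 4: Proof of \textup{(iii)}.}
Since $|\phi|\lesssim h$, we have $|J|\lesssim\eta$, and so $|\tilde p-p|\lesssim\eta^2$. Test \eqref{phieq} against $\chi_{c_*R}X$. The nonlinear terms and $(\phi,\partial_t(\chi_{c_*R}X))$ are $O(h^2s)$, which is $o(w(R)/R)$. Also,
\[
\int\chi_{c_*R}\,X\otimes X=\frac{8\pi^2}{3\lambda^2}\,(1+O(\eta^2))\,\mathrm{Id}.
\]
The function $(\Delta+3Q_i^2)(\chi_{c_*R}X)$ is supported in $c_*R\le r\le2c_*R$. There $X$ agrees with $-\nabla(8r^{-2})$ up to a relative error $O(\eta^2)$. Since $-\Delta(8r^{-2})$ is $32\pi^2$ times the Dirac mass at $\xi$, Green's formula and \eqref{field} give
\[
\big(\phi,(\Delta+3Q_i^2)(\chi_{c_*R}X)\big)=32\pi^2\nabla P_i(\xi)+O(w(R)/R).
\]
Multiply the tested equation by $3\iota\lambda/(8\pi^2)$ and use $|\lambda'J|\lesssim\eta w(\ell)$. We find
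\[
(R\tilde p_i)'=12\,\iota_i\lambda_i\nabla P_i(\xi_i)+O(\eta w(\ell)).
\]
Since $q=q(p)+O(\mu)$, formula \eqref{gradF} shows that the main term is $-\frac34h^2R(\nabla_iF(p)+O(\mu))$. Now \eqref{plaw} follows from $R'=-\frac32ah^2R$ and \eqref{sizes}.
\end{proof}

\subsection{Dynamics of the modes}

\begin{prop}\label{modes}
For $t_0$ close to $T$, the modes split into two classes, independent of the solution, with the following properties on $[t_0,T_{exit})$.
\begin{enumerate}
\item[(i)] If $V_k$ is stable and $|V_k(t_0)|\le1$, then $|V_k|\le\frac32$ at all times.
\item[(ii)] If $V_k$ is unstable and $\pm V_k(t_1)>1$, then $\pm V_k(t)>0$ for all $t\ge t_1$.
\end{enumerate}
\end{prop}

\begin{proof}
For a core mode, test \eqref{epseq} against $\psi((x-\xi_i)/\lambda_i)$, which is orthogonal to $\partial_tQ_i$. The region $r\ge c_*R$ is negligible. Indeed $\psi$ is exponentially small there, while $(\partial_t-\Delta-3Q_i^2)\eps$ is bounded on $\R^4$ by a power of $1/\tau$. The term $\mathcal E$, the other bubbles and the motion of the test function give relative errors $O(\tau^{\delta_1}+\eta^2+\ell w(\ell))=o(s^{-1/2})$. Hence
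\[
\lambda_i^2V_k'=\varsigma V_k+o(1).
\]

For a position mode, linearize \eqref{plaw} at $z$ and use $2\tau h^2\to1$. This gives
\[
\tau V_k'=e_kV_k+o(1),
\]
where $e_k\ne0$ is an eigenvalue of $\mathcal A+\delta'$.

For an outer mode, the function $\zeta(y,s)=(u-U)(\sqrt\tau y,t)$ solves
\begin{gather*}
\partial_s\zeta=\Big(\Delta-\frac y2\cdot\nabla+\frac32\Big)\zeta+\mathcal R,\\
|\mathcal R|\lesssim(|v|+\tau^{\delta/2})W+\tau\sum_j(Q_j^3+h^2Q_j),
\end{gather*}
with $v$ as in Lemma \ref{bg}. The function $W/w_0$ is bounded in $L^4(\varrho\,dy)$. By \eqref{U2},
\[
\int|\mathcal R\,\mathfrak h_l|\varrho\,dy\lesssim\frac{w_0}s+\frac\ell\tau\lesssim\frac{w_0}s .
\]
Therefore $\tau V_k'=(1+\delta-\frac12\deg\mathfrak h_l)V_k+o(1)$, and the coefficient is positive.

For a charge mode, \eqref{mlaw} shows that over a time step of length $c_*^2R^2$,
\[
[V_k]=\frac{2c_*^2}{\sigma s}\big(e_kV_k+o(1)\big),
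\]
where $e_k\ne0$ is an eigenvalue of $\cM(z)$. Within one step, $V_k$ varies by $O(1/s)$.

Call a mode stable or unstable according to whether its coefficient is negative or positive. In each of the four cases, (i) and (ii) follow at once.
\end{proof}

\section{CLOSING THE BOOTSTRAP AND PROOF OF THEOREM \ref{main}}\label{s4}

\subsection{Closing the bootstrap}

\begin{prop}[Improved control]\label{control}
On $[t_0,T_{exit})$ we have $\|\eps/W\|_{L^\infty}=o(1)$ and $|p-z|+|q-c|\lesssim\tau^{\delta/4}$.
\end{prop}

\begin{proof}
The second bound follows from the bounds on the position and charge modes, together with $|\tilde p-p|\lesssim\eta^2$.

For the first, take any sequence of solutions with $t_{0,n}\to T$, and points $(x_n,t_n)$ with $t_n$ in the trapped interval of the $n$-th solution. It is enough to prove that $(\eps/W)(x_n,t_n)\to0$ along a subsequence. Let $\rho=d(x_n,t_n)$. Normalizing factors are evaluated at $t_n$. After passing to a subsequence, one of the four cases below occurs.

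In the first three cases we rescale to obtain functions $\zeta_n$ such that $\zeta_n$ and $(\partial_t-\Delta)\zeta_n$ are locally bounded. By \eqref{init}, their initial values tend to $0$ locally uniformly. Parabolic estimates give a subsequence which converges locally uniformly, up to the rescaled initial time if that time stays bounded. In the latter event the limit vanishes initially, and we extend it by zero to earlier times. The limit $\zeta$ is thus always an ancient solution.

\step{Case 1: $\rho\lesssim\ell$.}
Let $\xi_i$ be the centre nearest to $x_n$, and set
\[
\zeta_n(y,t)=w(\ell)^{-1}\eps\big(\xi_i(t_n)+\lambda_i(t_n)y,\ t_n+\lambda_i(t_n)^2t\big).
\]
By \eqref{speed}, $\lambda_i$ and $\xi_i$ change by $o(\ell)$ on bounded rescaled time intervals. Lemma \ref{rough} shows that
\[
\partial_t\zeta+H\zeta=\sum_kb_k(t)Z^k,\qquad|\zeta|\lesssim(1+|y|)^{-\kappa},
\]
with bounded functions $b_k$. By \eqref{dec}, $(\zeta,\chi Z^k)=0$. The core modes are bounded and contain the factor $\sqrt s$, so $(\zeta,\psi)=0$. Lemma \ref{liouville} gives $\zeta=0$.

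\step{Case 2: $\ell\ll\rho\ll\sqrt\tau$.}
Freeze the bubbles at time $t_n$ by setting
\begin{gather*}
\hat\eps=\eps+\sum_j\iota_j\big(Q_j-Q_j(t_n)\big),\\
\zeta_n(y,t)=w(\rho)^{-1}\hat\eps(x_n+\rho y,\ t_n+\rho^2t).
\end{gather*}
Let $\mathcal P$ be the set of finite limits of $(\xi_j(t_n)-x_n)/\rho$. It is finite and lies at distance $1$ from the origin. On bounded rescaled time intervals the centres move by $O(\rho^2w(\ell))=o(\rho)$. On compact sets away from $\mathcal P$, the bounds \eqref{osc} and \eqref{speed} give
\[
|Q_j-Q_j(t_n)|\lesssim\frac{|[\lambda_j]|}{\rho^2}+\frac{\ell\,|[\xi_j]|}{\rho^3}\lesssim\frac{w(\rho)}{(\log(\rho/\ell))^{1/4}}+\frac\ell\rho w(\ell)=o(w(\rho)).
\]
So $\hat\eps-\eps=o(w(\rho))$ there. Moreover, by \eqref{epseq},
\[
(\partial_t-\Delta)\hat\eps=3Q_i^2\eps+\mathcal E+\sum_j\iota_j\big(Q_j^3-Q_j(t_n)^3\big)=o(\rho^{-2}w(\rho)).
\]
Thus $\zeta$ solves the heat equation away from $\mathcal P$, and $|\zeta|\lesssim\operatorname{dist}(y,\mathcal P)^{-\kappa}$. The singularities are removable because $\kappa<2$. Representing $\zeta(t)$ by the heat kernel from a time $t'$ gives $|\zeta(t)|\lesssim(t-t')^{-\kappa/2}$. Letting $t'\to-\infty$, we get $\zeta=0$.

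\step{Case 3: $\rho\approx\sqrt\tau$.}
With $\tau_n=T-t_n$, set
\[
\zeta_n(y,t)=w_0^{-1}(u-U)(\sqrt{\tau_n}\,y,\ T+\tau_nt),\qquad t\le-1 .
\]
The bubbles contribute $o(1)$ locally in $y\ne0$, because $\ell/\tau\ll w_0$. We have
\begin{equation}\label{diff}
(\partial_t-\Delta)(u-U)=\mathcal V\,(u-U),\qquad\mathcal V=u^2+uU+U^2 .
\end{equation}
By Lemma \ref{bg}, $\partial_t\zeta=\Delta\zeta+\frac3{2|t|}\zeta$ for $y\ne0$. The singularity at $0$ is again removable. So $|t|^{3/2}\zeta$ solves the heat equation, and it is bounded by a multiple of
\[
|t|^{1+\delta}\Big(\big(|y|/\sqrt{|t|}\big)^{-\kappa}+\big(|y|/\sqrt{|t|}\big)^4\Big).
\]
The heat kernel representation from time $t'$ bounds its third derivatives at any point $(y,-1)$ by $C|t'|^{\delta-1/2}$, which tends to $0$ as $t'\to-\infty$. Hence $\zeta(\cdot,-1)$ is a $G$-invariant polynomial of degree at most two. The bound on the outer modes makes it orthogonal to every $\mathfrak h_l$ in $L^2(\varrho)$. So it vanishes.

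\step{Case 4: $\rho\gg\sqrt\tau$.}
We use the maximum principle in the region $|x|\ge10\sqrt\tau$. There $W\approx W_{\rm out}$ and $u-U=\eps+o(w_0)$, so
\[
\tau\mathcal V=3\tau U^2+o(1)\le2+o(1).
\]
Write $W_{\rm out}=\min(F_1,F_2)$, with $F_1=\tau^{\delta-5/2}|x|^4$ and $F_2=\tau^{(\delta-1)/2}$. Then
\[
\tau(\partial_t-\Delta)F_1=\Big(\frac52-\delta-\frac{24\tau}{|x|^2}\Big)F_1\ge2.2\,F_1,\qquad\tau(\partial_t-\Delta)F_2=\frac{1-\delta}2F_2 .
\]
Where $F_2\le F_1$, we have $|x|\ge\tau^{1/2-\delta/8}$. There \eqref{U1}, with $\alpha$ small, gives $\tau\mathcal V=o(1)$. Thus, at every point, the smaller of $F_1,F_2$ is a strict supersolution of \eqref{diff}.

On the parabolic boundary of the region, $u-U=o(W_{\rm out})$ by \eqref{init} and Case 3. Also $u-U$ vanishes at spatial infinity. Considering a first point of contact, we conclude that $u-U=o(W_{\rm out})$ in the whole region.
\end{proof}

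\begin{prop}\label{shoot}
For $t_0$ close to $T$, there are smooth $G$-invariant data in $\dot H^1\cap L^\infty$ for which $T_{exit}=T$.
\end{prop}

\begin{proof}
Let $\mathbb D$ be the cube of vectors $\mathsf v=(\mathsf v_k)$, indexed by the unstable modes, with $|\mathsf v_k|\le\frac32$. Put $\mathsf v_k=0$ for the stable modes. At time $t_0$, choose $p$ and $m$ so that the coordinates of $\tau^{-\delta'}(p-z)$ and $m/\mu$ are the corresponding $\mathsf v_k$. This determines $q=\cM(p)^{-1}(\one+m)$, and hence all $\lambda_j$ and $\xi_j$.

Take a smooth radial $\tilde\psi$ supported in $3\le|y|\le4$ with $(\tilde\psi,\psi)=1$. Take $G$-invariant functions $\mathfrak g_l\in C_c^\infty(\R^4\setminus\{0\})$ dual to the $\mathfrak h_l$ in $L^2(\varrho)$. Define $u(t_0)$ by \eqref{dec} and
\[
\eps(t_0)=\frac1{\sqrt s}\Big(w(\ell)\sum_j\mathsf v_{(j)}\,\tilde\psi\Big(\frac{x-\xi_j}{\lambda_j}\Big)+w_0\sum_l\mathsf v_{[l]}\,\mathfrak g_l\Big(\frac x{\sqrt\tau}\Big)\Big).
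\]
Here $(j)$ is the index of the core mode of the $j$-th bubble, and $[l]$ is the index of the $l$-th outer mode. The orthogonality conditions hold because the supports are disjoint. Moreover \eqref{init} holds, and $V_k(t_0)=\mathsf v_k+o(1)$ for every mode. In particular \eqref{boot} holds at $t_0$.

For each unstable mode, let $O_k^\pm$ be the set of $\mathsf v\in\mathbb D$ such that $\pm V_k(t)>1$ for some $t\in[t_0,T_{exit})$. This set is open in $\mathbb D$ by continuous dependence, and it contains the face $\mathsf v_k=\pm\frac32$. By Proposition \ref{modes}, $O_k^+\cap O_k^-=\emptyset$. The continuous functions
\[
\operatorname{dist}(\mathsf v,\mathbb D\setminus O_k^+)-\operatorname{dist}(\mathsf v,\mathbb D\setminus O_k^-)
\]
therefore have opposite signs on opposite faces. By the Poincar\'e--Miranda theorem they have a common zero. This zero lies in none of the sets $O_k^\pm$.

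For the corresponding solution, all modes satisfy $|V_k|\le\frac32$ on $[t_0,T_{exit})$. Proposition \ref{control} improves the other two bounds in \eqref{boot}. Suppose that $T_{exit}<T$. Then $u$ is bounded up to $T_{exit}$, and the parameters converge by \eqref{speed}. So the solution, the decomposition and \eqref{boot} all continue beyond $T_{exit}$. This contradiction proves that $T_{exit}=T$.
\end{proof}

\subsection{Proof of Theorems \ref{pde} and \ref{main}}
The solution of Proposition \ref{shoot} satisfies \eqref{boot} on $[t_0,T)$. Thus $p\to z$, $q\to c$ and $\|\eps\|_{L^\infty}\lesssim\tau^{(\delta-1)/2}$. This proves Theorem \ref{pde}.

By \eqref{U2},
\[
\log R=-\frac{3a}4s-a\log s+\text{const}+o(1)\qquad\text{as }t\to T.
\]
So $\ell\sim C\tau^{(3a-1)/2}s^{-2a}$ for some $C>0$. The bubbles are well separated and $h\ell=\eta^2\to0$. Hence
\[
\|u(t)\|_{L^\infty}\sim\frac8{\ell\,\min_j|c_j|}.
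\]
This is \eqref{rate} with $\beta=(3a-1)/2$, because $2a=(4\beta+2)/3$.

Near any point $x\ne0$ we have $\sqrt\tau\,u\to0$ uniformly. By the criterion of Giga and Kohn \cite[Theorem 2.1]{GK2}, a point near which $\sqrt\tau\,|u|$ is sufficiently small is not a blow-up point. So $u$ blows up only at the origin.

Let $\mathcal B$ be the set of numbers $(3a-1)/2$, where $a>\frac23$ is the constant of a cluster. It is dense in $(\frac12,\infty)$ by Theorem \ref{dense}, and it contains the four stated values by \eqref{examples}. Translating $t_0$ to $0$ completes the proof of Theorem \ref{main}. \qed

\smallskip
We finally justify the remark on the energy $\int(\frac12|\nabla u|^2-\frac14u^4)$. Since $\sqrt{2\tau}\,u(\sqrt\tau y,t)\to1$ locally uniformly in $y\ne0$, we have $\|u(T-\frac\tau2)-u(T-\tau)\|_{L^2}^2\gtrsim\tau$. Each dyadic time interval thus dissipates a fixed amount of energy, and the energy tends to $-\infty$.

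\appendix
\section{THE TYPE I BACKGROUND}\label{appA}

We prove Lemma \ref{bg} by the classical methods of \cite{FM,FK}. Standard theory shows that $U$ is smooth, positive, radially nonincreasing, in $\dot H^1$, and vanishes at infinity.

\step{Step 1: The rate.}
The function $J=\partial_tU-\frac34U^3$ vanishes at $t=0$, and
\[
(\partial_t-\Delta-3U^2)J=\tfrac92U|\nabla U|^2\ge0 .
\]
So $J\ge0$. This gives $T<\infty$ and $U^2\le2/(3\tau)$. The derivative bounds follow from parabolic regularity. Since $h'\le h^3$, we have $h^2\ge1/(2\tau)$. By Giga and Kohn \cite{GK1}, whose result covers the critical exponent, the type I bound implies that $\sqrt{2\tau}\,U(\sqrt\tau y,t)$ converges locally uniformly to $0$ or $\pm1$. Therefore $v\to0$.

\step{Step 2: Spatial decay.}
Let $2<q<3$ and $r=|x|$. Put $P=-r^{-1}\partial_rU$ and $\Phi=\epsilon e^{-t}U^q$. With $\Delta_6=\partial_r^2+\frac5r\partial_r$, we have $(\partial_t-\Delta_6-3U^2)P=0$ and $(\partial_t-\Delta_6)U=U^3+2P$. Hence
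\[
\Big(\partial_t-\Delta_6-3U^2+\frac{2q\Phi}U\Big)(P-\Phi)\ge\Phi\Big(1+(3-q)U^2-\frac{2q\Phi}U\Big).
\]
For small $\epsilon$ the right side is nonnegative, and $P=U^2/8\ge\Phi$ at $t=0$. The maximum principle gives
\begin{equation}\label{FMbound}
-\partial_rU\ge c_q\,rU^q .
\end{equation}
Integration yields $U\le C_qr^{-2/(q-1)}$, which completes \eqref{U1}.

\step{Step 3: The logarithmic correction.}
The function $v$ solves
\[
\partial_sv=\Big(\Delta-\frac y2\cdot\nabla+1\Big)v+\mathcal Wv,\qquad\mathcal W=\tfrac12v(3+v).
\]
The potential $\mathcal W$ is bounded and tends to $0$ locally uniformly. Its positive part tends to $0$ uniformly, because $-1\le v\le v(0,s)$.

Let $\mathfrak h=|y|^2-8$. In $L^2(\varrho)$, write $v=v_++b\mathfrak h+v_-$ according to the eigenvalues $1$, $0$ and $\le-1$ of the linear operator on radial functions. Projecting the equation gives, as $s\to\infty$,
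\[
\|v_+\|'\ge\|v_+\|-o(\|v\|),\qquad b'=o(\|v\|),\qquad\|v_-\|'\le-\|v_-\|+o(\|v\|).
\]
We also know that $\|v\|\to0$. The elementary ODE lemma of \cite{FK} then says that either $\|v\|$ decays exponentially, or $\|v_+\|+\|v_-\|=o(|b|)$. By \eqref{FMbound}, $\|v\|\ge c_q'e^{-(3-q)s/2}$ for every $q<3$. So the second alternative holds. In particular $b\ne0$ and $b'=o(|b|)$ for large $s$.

Hypercontractivity of the Ornstein--Uhlenbeck semigroup gives, for a fixed $s_*$,
\[
\|v(s)\|_{L^6(\varrho)}\lesssim\|v(s-s_*)\|_{L^2(\varrho)}\lesssim|b(s)| .
\]
Hence $\|\mathcal Wv\|\lesssim b^2$. Duhamel's formula, applied forward for $v_-$ and from $s=\infty$ for $v_+$, gives $\|v_+\|+\|v_-\|\lesssim b^2$. Since $\int\mathfrak h^2\varrho=32$ and $\int\mathfrak h^3\varrho=256$, we obtain $b'=12b^2+O(|b|^3)$. Thus
\[
b=-\frac1{12s}+O\Big(\frac{\log s}{s^2}\Big).
\]
Local parabolic regularity gives $v(0,s)=-8b+O(b^2)$, and \eqref{U2} follows. \qed

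\section{A LIOUVILLE LEMMA}

\begin{lem}\label{liouville}
Let $0<\kappa<1$. Suppose that $\zeta$ is continuous on $\R^4\times(-\infty,0]$, that $|\zeta|\lesssim(1+|y|)^{-\kappa}$, and that $\partial_t\zeta+H\zeta=\sum_kb_k(t)Z^k$ in distributions, with $b_k\in L^\infty$. If $(\zeta(t),\psi)=0$ and $(\zeta(t),\chi Z^k)=0$ for all $t$ and $k$, then $\zeta=0$.
\end{lem}

\begin{proof}
The distribution $f=H\zeta$ solves $\partial_tf+Hf=0$, so it is smooth. Rescale to a parabolic cylinder of radius $(1+|y|)/2$ about a point $y$. The rescaled potential is bounded together with its derivatives, and the bound on $\zeta$ controls $f$ in a negative Sobolev norm. Interior estimates then give $|f|\lesssim(1+|y|)^{-2-\kappa}$. Thus $f$ is bounded in $L^2$, and $f(t)=e^{-(t-t')H}f(t')$ for $t'<t$.

Integration by parts shows that $f$ is orthogonal to $\psi,Z^1,\dots,Z^4$. On the orthogonal complement of these functions, $H$ is nonnegative and has trivial kernel. So $e^{-tH}\to0$ strongly there as $t\to\infty$. Consequently
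\[
\|f(t)\|_{L^2}^2=\big(f(t'),e^{-(t-t')H}f(t)\big)\to0\qquad\text{as }t'\to-\infty .
\]
Hence $H\zeta=0$. By the decay of $\zeta$, we have $\zeta=(-\Delta)^{-1}(3Q^2\zeta)\in\dot H^1$. So $\zeta(t)$ is a combination of the $Z^k$, and the conditions $(\zeta,\chi Z^k)=0$ force it to vanish.
\end{proof}

\end{document}
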